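\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,mathtools,microtype}
\usepackage[a4paper,margin=23mm]{geometry}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\1}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,d}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\smin}{\operatorname{min}}
\newcommand{\br}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}

\title[A weighted proof of the cone square function estimate]
{A weighted proof of the square function estimate for cones in arbitrary dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We give a short, self-contained proof of the square function estimate for the
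light cone in $\R^d$, $d\ge3$, with loss $\log(2R)$ at $p=2(d-1)/(d-2)$.
Temur deduced this estimate, with loss $[\log(2R)]^{5/p}$, from OpenAI's local
smoothing theorem and its Monge--Amp\`ere energies. We assume none of those
results. An integration by parts gives a weighted $L^2$ inequality, and an
obstacle problem supplies the weight.
\end{abstract}
\maketitle

\section{Introduction}
Fix $n\ge2$, $C_0\ge2$ and $0<r_0<r_1$, and write $d=n+1$. Given $R\ge2$ and an
$R^{-1/2}$-separated set $\{\omega_\theta\}\subset S^{n-1}$, consider the sectors
\[
 \theta=\left\{(\xi,\tau)\in\R^n\times\R:\ r_0\le|\xi|\le r_1,\quad
 \Bigl|\frac\xi{|\xi|}-\omega_\theta\Bigr|\le\frac{C_0}{\sqrt R},\quad
 \bigl|\tau-|\xi|\bigr|\le\frac{C_0}R\right\}.
\]

\begin{theorem}[Cone square function estimate]\label{thm:main}
Let $p_n=2n/(n-1)$ and $2\le p\le p_n$. If $f_\theta$ are Schwartz functions
with $\supp\widehat f_\theta\subset\theta$, then
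\begin{equation}\label{eq:main}
 \Bigl\|\sum_\theta f_\theta\Bigr\|_{L^p(\R^d)}
 \le C\,[\log(2R)]^{n(1-2/p)}
 \Bigl\|\Bigl(\sum_\theta|f_\theta|^2\Bigr)^{1/2}\Bigr\|_{L^p(\R^d)},
\end{equation}
where $C$ depends only on $n,C_0,r_0,r_1$.
\end{theorem}

This contains Theorem 1 of Temur \cite{Temur} and removes its external
hypotheses. The power of the logarithm in \cite{Temur} is $5/p_n\ge5/4$ at
$p=p_n$, where ours is $1$. For $p<p_n$ it is $n(1-2/p)(5/p_n+1)$.

\subsection{Earlier work and the origin of the ideas}
The case $d=3$, with loss $R^\eps$, is due to Guth, Wang, and Zhang \cite{GWZ}.
In that dimension Cushman, Demeter, and Wu \cite{CDW} found the optimal loss
$(\log R)^{1/4}$, which is better than \eqref{eq:main}. Temur treated $d=4$ in
\cite{Temur4} and all dimensions in \cite{Temur}, where it is also shown that
the endpoint loss is at least $c(\log R)^{1/p_n}$.

The only earlier proof in all dimensions that we know is that of \cite{Temur}.
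It rests on OpenAI's proof of local smoothing \cite{OAI}, for which we follow
the exposition of X.~Wang \cite{XW}. It imports the smooth solvability of a
family of quaternionic Monge--Amp\`ere Dirichlet problems (see also \cite{MZ}),
an energy balance on moving fibers, two-sided bounds for these energies, the
local smoothing theorem itself, and, for $p<p_n$, the maximal theorem of
\cite{DPP}. It then passes from a torus to $\R^n$ and from free waves to a
thickened cone. None of these steps occurs below.

We do borrow ideas, and we prove each in the form needed. The matrix $M_\zeta$,
the Gaussian lift, and the pairing of a conserved current with a quaternionic
Hessian come from \cite{OAI}. In particular, Lemma~\ref{lem:current} adapts the
conservation law in \cite[Section 2.1]{XW} to frequencies off the cone. From
\cite{Temur} we take the use of Cauchy--Schwarz at the radius where the Gaussian
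separates the sectors, and the interpolation on unrestricted vector spaces.
Quaternionic pluripotential theory goes back to Alesker \cite{Al}. The operators
$d_0,d_1$ are those of Wan and W.~Wang \cite{WW}, which W.~Wang extended to
Heisenberg and other step-two groups \cite{W1,W2}. Lemma~\ref{lem:det} follows
B\l ocki \cite{Bl}. Bounding second differences of an envelope by means of
symmetries is a method of Bedford and Taylor \cite{BT}. Lemma~\ref{lem:mean} is
a weak Harnack inequality of a classical kind; compare \cite{Bony,Gav}.
Controlling Fourier multipliers by weighted $L^2$ inequalities is an old
proposal of Stein \cite{St}.

\subsection{The proof}
By duality we must bound $\int|\sum f_\theta|^2w$ for $w\in L^n(\R^d)$. Our
departure from \cite{OAI,Temur} is to attach a single potential to the weight
$w$, in place of a family of potentials to the wave. We add a variable
$z\in\C^n$ and majorize $w$, near $z=0$, by a function $U(x,z)\ge0$ whose
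quaternionic Hessian is almost nonpositive. The problem then splits into two
independent parts.

Section~\ref{sec:weighted} shows that, up to a negligible error, every such $U$
satisfies
\[
 \int\Bigl|\sum_\theta f_\theta\Bigr|^2w\lesssim
 \log R\int\sum_\theta|f_\theta|^2\,U_*,\qquad U_*(x)=\min_{|z|\le1}U(x,z).
\]
This part is linear in $U$. Section~\ref{sec:weight} shows that for the least
such majorant, $U_*$ has $L^n$ norm $O(\log R)\|w\|_n$. The reason is that the
Hessian of the least majorant degenerates wherever it does not touch the
obstacle. This part involves no waves. Section~\ref{sec:end} combines the two.

\section{The cone and its sectors}\label{sec:cone}
We write $x\in\R^d$ for the spacetime variable, $\zeta=(\xi,\tau)$ for its
frequency, and $m(D)$ for the operator multiplying $e^{i\zeta\cdot x}$ by
$m(\zeta)$. Put $\br x=(1+|x|^2)^{1/2}$ and $\rho(x)=\br x^{-d-1}$. Dot products
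are complex bilinear. Implicit constants depend only on $n,C_0,r_0,r_1$ unless
we say otherwise.

There are $O(R^{(n-1)/2})$ sectors, so by Cauchy--Schwarz we may assume that $R$
is large. After splitting the family in two and reflecting, we may also assume
that every $\omega_\theta$ has nonnegative first coordinate.

\subsection{A matrix model}
Write $\xi=(\xi_1,\xi')$ and $z=(z_1,z')\in\C\times\C^{n-1}$. The map
\[
 \zeta\longmapsto M_\zeta=
 \begin{pmatrix}\tau-\xi_1&-\xi'^{\,T}\\-\xi'&(\tau+\xi_1)I_{n-1}\end{pmatrix}
\]
is a linear bijection from $\R^d$ onto the real symmetric $n\times n$ matrices
whose lower right block is scalar. On the half-space $\tau+\xi_1>0$ we use the
coordinates
\[
 \kappa=\tau+\xi_1,\qquad v=\xi'/\kappa,\qquad\sigma=(\tau^2-|\xi|^2)/\kappa .
\]
Since $\tau-\xi_1=\sigma+\kappa|v|^2$,
\begin{equation}\label{eq:M}
 z^*M_\zeta z=\sigma|z_1|^2+\kappa|z'-z_1v|^2,\qquad
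 M_\zeta\binom1v=\binom\sigma0 .
\end{equation}
Let $v_\theta=\omega_\theta'/(1+\omega_{\theta,1})$ be the stereographic image of
$\omega_\theta$. These points lie in the unit ball and are
$cR^{-1/2}$-separated. On $\theta$ we have $\kappa\asymp1$,
$|v-v_\theta|\lesssim R^{-1/2}$ and $|\sigma|\lesssim R^{-1}$.

\subsection{Rescaling and the summation operator}
Define a real $n\times n$ matrix $A_\theta$ and a real $d\times d$ matrix
$\Lambda_\theta$ by
\begin{equation}\label{eq:A}
 A_\theta z=(\sqrt R\,z_1,\ z'+\sqrt R\,z_1v_\theta),\qquad
 M_{\Lambda_\theta^T\zeta}=A_\theta^TM_\zeta A_\theta .
\end{equation}
The second definition makes sense because $A_\theta^TM_\zeta A_\theta$ has the
same lower right block as $M_\zeta$. We have $\|A_\theta\|\lesssim\sqrt R$ and
$\|\Lambda_\theta\|\lesssim R$. By \eqref{eq:M}, $\Lambda_\theta^T$ acts as
\[
 (\kappa,v,\sigma)\longmapsto(\kappa,\sqrt R\,(v-v_\theta),R\sigma).
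\]
Hence there is a function $m\in C_c^\infty(\{\kappa>0\})$, independent of $R$ and
$\theta$, with $m(\Lambda_\theta^T\zeta)=1$ on $\theta$. Fix $K\ge1$ such that
$|\sigma|\le K/2$ on $\supp m$. For an arbitrary family $g=(g_\theta)$, put
\[
 Tg=\sum_\theta m(\Lambda_\theta^TD)g_\theta,\qquad
 |g|=\Bigl(\sum_\theta|g_\theta|^2\Bigr)^{1/2}.
\]
The family in Theorem~\ref{thm:main} is sent by $T$ to $\sum f_\theta$. The
multipliers have boundedly overlapping supports, so
\begin{equation}\label{eq:L2}
 \|Tg\|_2\lesssim\|g\|_2 .
\end{equation}
On these supports $\kappa\asymp1$, $|v|\lesssim1$ and $|R\sigma/K|\le1/2$.

\section{Preliminaries}\label{sec:prelim}
Besides the Riesz--Thorin theorem for $L^p(\ell^2)$ and It\^o's formula, we use
one classical result, Alexandrov's theorem \cite[Sections 6.3--6.4]{EG}: a convex
function is locally Lipschitz, its distributional Hessian is a nonnegative
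matrix-valued measure, and at almost every point it has a second-order Taylor
expansion whose Hessian is the density of the absolutely continuous part of that
measure.

\subsection{The Hessian}
We work on $\R^d\times\C^n$ with Lebesgue measure. Define
$E_{jk}=E_{kj}\in\R^d$ by $\zeta\cdot E_{jk}=(M_\zeta)_{jk}$, and regard these
vectors also as constant vector fields in $x$. For $1\le j\le n$, put
\[
 \partial_j=\frac\partial{\partial z_j},\qquad X_j=\sum_kz_kE_{jk}.
\]
These fields and their conjugates are divergence free. The only nonzero
commutators among them are
\begin{equation}\label{eq:comm}
 [\partial_j,X_k]=[\bar\partial_j,\bar X_k]=E_{jk}.
\end{equation}
Let $u$ be real, and let $\nabla^2u$ be its ordinary Hessian in all variables,
extended complex bilinearly. Define a Hermitian form in $(a,b)\in\C^{2n}$ by
\begin{equation}\label{eq:H}
\begin{gathered}
 H_u(a,b)=\nabla^2u(Y,\bar Y)+\nabla^2u(Z,\bar Z),\\
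 Y=a\cdot\partial+b\cdot\bar X,\qquad Z=b\cdot\bar\partial-a\cdot X .
\end{gathered}
\end{equation}
We identify a scalar $c$ with the form $c(|a|^2+|b|^2)$. Thus $H_{|z|^2}=1$.
Note that $\nabla^2u\ge0$ implies $H_u\ge0$. Note also that $H$ is homogeneous of
degree two under the dilations $(x,z)\mapsto(r^2x,rz)$. Put
\[
 B_r=\{|x|\le r^2,\ |z|\le r\},\qquad
 Lu=\sum_{j=1}^nH_u(e_j,0)=\sum_{j=1}^n(\partial_j\bar\partial_j+X_j\bar X_j)u .
\]
For $\eps>0$, call $U$ an \emph{$\eps$-weight} if it is smooth, nonnegative,
constant outside a compact set, and $H_U\le\eps$. As above,
$U_*(x)=\min_{|z|\le1}U(x,z)$.

\subsection{A mean value inequality}
Fix $N=2d+2n+3$.

\begin{lemma}[Averages over rescaled balls]\label{lem:mean}
If $U$ is an $\eps$-weight, then for all $x$ and $\theta$,
\[
 \iint U(x+\Lambda_\theta y,A_\theta z)\br y^{-N}\br z^{-N}\dd y\dd z
 \lesssim U_*(x)+\eps R .
\]
\end{lemma}
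\begin{proof}
Let $V\ge0$ be smooth and constant outside a compact set, with $LV\le\delta$ for
some $\delta>0$. We claim that
\begin{equation}\label{eq:harnack}
 \frac1{|B_r|}\int_{B_r}V\lesssim\min_{B_r}V+\delta r^2 .
\end{equation}
By dilation, assume $r=1$. Let $\beta,\beta'$ be independent Brownian motions in
$\C^n$ with generator $\sum\partial_j\bar\partial_j$. Given
$q^0=(x^0,z^0)\in B_1$, the process
\[
 z(t)=z^0+\beta(t),\qquad
 x(t)=x^0+2\Re\sum_{j,k}\int_0^tz_k(s)E_{jk}\dd\beta_j'(s)
\]
has generator $L$. It\^o's formula gives
$\mathbb E\,V(x(1),z(1))\le V(q^0)+\delta$.

Given the path $z(\cdot)$, the vector $x(1)-x^0$ is a centered Gaussian with
covariance form $\Sigma(\zeta)=2\int_0^1|M_\zeta z(t)|^2\dd t$. Given only
$z(1)=z$, the path is $(1-t)z^0+tz$ plus a Brownian bridge. It spans $\C^n$
almost surely, and then $\Sigma$ is positive definite. So $(x(1),z(1))$ has the
density
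\[
 \pi^{-n}e^{-|z-z^0|^2}\,\mathbb E\,\gamma_\Sigma(x-x^0),
\]
where $\gamma_\Sigma$ is the Gaussian density and the expectation is over the
bridge. This function of $(q^0,x,z)$ is everywhere positive, and it is lower
semicontinuous by Fatou's lemma. It therefore has a positive lower bound on
$B_1\times B_1$, depending only on $n$. This proves \eqref{eq:harnack}.

Now take $V(y,z)=U(x+\Lambda_\theta y,A_\theta z)$. Since
$\zeta\cdot(a\cdot X)=a^TM_\zeta z$, \eqref{eq:A} shows that this affine change
of variables carries $a\cdot X$ to $(A_\theta a)\cdot X$. It also carries
$a\cdot\partial$ to $(A_\theta a)\cdot\partial$. Hence
$LV=\sum_jH_U(A_\theta e_j,0)\lesssim\eps R$. Moreover
\begin{equation}\label{eq:Ainv}
 A_\theta^{-1}z=(z_1/\sqrt R,\ z'-z_1v_\theta)
\end{equation}
has length at most $2$ when $|z|\le1$, so $\min_{B_r}V\le U_*(x)$ for $r\ge2$.
Multiply \eqref{eq:harnack} by $r^{-N}|B_r|\asymp r^{-3}$ and sum over
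$r=2,4,8,\ldots$.
\end{proof}

\subsection{A determinant inequality}
Here $\det$ is the ordinary determinant of a Hermitian form on $\C^{2n}$.

\begin{lemma}[B\l ocki-type inequality]\label{lem:det}
Let $V\in C_c^\infty$ be real and supported in $\{|z|\le r\}$, where $r\ge2$.
Suppose $H_V\le\eps$, where $\eps>0$. Then for every $c>0$,
\[
 \int_{\{|z|\le1\}}(V-c)_+^n\lesssim
 (\log r)^n\int_{\{V>c\}}\det(\eps-H_V)^{1/2}.
\]
\end{lemma}
\begin{proof}
\textbf{Linear algebra.} Let $J(a,b)=(-\bar b,\bar a)$ on $\C^{2n}$. This map is
antiunitary, $J^2=-1$, and $J\alpha\perp\alpha$. Identify
$\bigwedge^{2n}\C^{2n}$ with $\C$ by setting
$\bigwedge_{j=1}^n(e_j\wedge Je_j)=1$. Then for all $\alpha_j\in\C^{2n}$,
\begin{equation}\label{eq:pos}
 \textstyle\bigwedge_{j=1}^n(\alpha_j\wedge J\alpha_j)\ge0 .
\end{equation}
Indeed, this is the determinant of the linear map $e_j\mapsto\alpha_j$,
$Je_j\mapsto J\alpha_j$, which commutes with $J$. Its nonreal eigenvalues come in
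conjugate pairs. Its real eigenvalues have even multiplicity, because
$J$-invariant subspaces have even dimension.

To a two-form $\Theta=\sum_i\lambda_i\,\alpha_i\wedge J\alpha_i$ with real
$\lambda_i$, associate the Hermitian form
\begin{equation}\label{eq:herm}
 H(\nu)=\Theta(\nu,J\nu)
 =\sum_i\lambda_i\bigl(|\nu\cdot\alpha_i|^2+|\nu\cdot J\alpha_i|^2\bigr).
\end{equation}
It determines $\Theta$ by polarization. Write $\Theta\ge0$ if $H\ge0$. Since
$H(J\nu)=H(\nu)$, the eigenspaces of $H$ are $J$-invariant. We can therefore
rewrite $\Theta$ with $n$ terms, in which the vectors $\alpha_i,J\alpha_i$ form
an orthonormal basis and the $\lambda_i$, each counted twice, are the eigenvalues
of $H$. For this basis the product in \eqref{eq:pos} equals $1$. It follows that
a product of $n$ nonnegative two-forms is nonnegative, and that
$\Theta^n=n!\,(\det H)^{1/2}$ when $\Theta\ge0$.

\textbf{Integration by parts.} On functions with values in $\bigwedge\C^{2n}$,
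define
\[
 d_0=\sum_{j=1}^n(e_j\wedge\partial_j+e_{n+j}\wedge\bar X_j),\qquad
 d_1=\sum_{j=1}^n(e_{n+j}\wedge\bar\partial_j-e_j\wedge X_j),\qquad
 \Omega=d_0d_1 .
\]
By \eqref{eq:comm} and the symmetry of $E_{jk}$, we have $d_0^2=d_1^2=0$ and
\[
 d_0d_1+d_1d_0=-\sum_{j,k}(e_j\wedge e_k+e_{n+j}\wedge e_{n+k})\wedge E_{jk}=0 .
\]
Both operators obey the graded Leibniz rule, so they annihilate every product
$\Xi=\Omega u_1\wedge\dots\wedge\Omega u_{n-1}$. Thus, for smooth functions
$u,\psi$ with $u$ compactly supported,
\begin{equation}\label{eq:ibp}
 \int u\,\Omega\psi\wedge\Xi=-\int d_0u\wedge d_1\psi\wedge\Xi
 =\int\psi\,\Omega u\wedge\Xi .
\end{equation}

For real $u$, the Hermitian form associated with $\Omega u$ is $H_u$. To see
this, note that the first-order part $-\sum(E_{jk}u)\,e_j\wedge e_k$ of
$\Omega u$ vanishes. By linearity we may then assume that
$\nabla^2u=\ell\otimes\ell$ at the given point, with $\ell$ a real linear
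function. With $\alpha=d_0\ell$ we have $d_1\ell=J\alpha$ and
$\Omega u=\alpha\wedge J\alpha$. For $\nu=(a,b)$ we have $\nu\cdot\alpha=Y\ell$
and $\nu\cdot J\alpha=Z\ell$, so \eqref{eq:herm} agrees with \eqref{eq:H}.

\textbf{Iteration.} Put
\[
 \Theta=\Omega(\eps|z|^2-V)\ge0,\qquad\psi=\log(1+|z|^2)-\log(1+r^2).
\]
Then $H_\psi\ge(1+|z|^2)^{-2}$, and $0\le-\psi\lesssim\log r$ on $\supp V$. Let
$\chi_0$ be smooth and nondecreasing with $0\le\chi_0\le\1_{(c,\infty)}$, and put
\[
 \chi_k(t)=\int_0^t\chi_{k-1},\qquad
 I_k=\int\chi_k(V)\,(\Omega\psi)^k\wedge\Theta^{n-k}.
\]
For $1\le k\le n$ the function $\chi_k$ is convex, so
$\Omega(\chi_k(V))\ge\chi_{k-1}(V)\,\Omega V\ge-\chi_{k-1}(V)\,\Theta$.
By \eqref{eq:ibp} and positivity,
\[
 I_k=\int\psi\,\Omega(\chi_k(V))\wedge(\Omega\psi)^{k-1}\wedge\Theta^{n-k}
 \lesssim(\log r)\,I_{k-1}.
\]
Therefore
\[
 \int_{\{|z|\le1\}}\chi_n(V)\lesssim I_n\lesssim(\log r)^nI_0
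 \lesssim(\log r)^n\int_{\{V>c\}}\det(\eps-H_V)^{1/2}.
\]
As $\chi_0$ increases to $\1_{(c,\infty)}$, $\chi_n(t)$ increases to
$(t-c)_+^n/n!$.
\end{proof}

\section{The weighted estimate}\label{sec:weighted}
\subsection{The Gaussian lift}
For $\widehat f\in C_c^\infty(\{\kappa>0\})$, define
\[
 f^\sharp(x,z)=(2\pi)^{-d}\int e^{i\zeta\cdot x-z^*M_\zeta z}\,\widehat f(\zeta)\dd\zeta .
\]
By \eqref{eq:M}, this function and its derivatives decay rapidly in $(x,z')$
while $z_1$ stays bounded. In this section $s=|z_1|^2$.

\begin{lemma}[The conservation law]\label{lem:current}
Let $F=f^\sharp$, $G=(\sigma(D)f)^\sharp$ and
$\mathbf F=(F_1,\ldots,F_n)=(f,v(D)f)^\sharp$. If $U$ is an $\eps$-weight and
$h=h(s)\ge0$ belongs to $C_c^\infty([0,\infty))$, then
\[
 \int U\,\Bigl[(sh')'\,|F|^2-2\,|h+2sh'|\,|F|\,|G|\Bigr]
 \le\eps\int h\,|\mathbf F|^2 .
\]
\end{lemma}
\begin{proof}
Put $P_j=\partial_j+i\bar X_j$ and $Q_j=\bar\partial_j+iX_j$. The choice
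$(a,b)=(\mathbf F,i\mathbf F)$ in \eqref{eq:H} gives $Y=\mathbf F\cdot P$ and
$Z=i\mathbf F\cdot Q$. Both $P_j\bar P_k$ and $Q_j\bar Q_k$ have first-order part
$-iE_{jk}$, and $\sum F_j\bar F_kE_{jk}U$ is real. Hence
\begin{equation}\label{eq:pointwise}
 \Re\sum_{j,k}F_j\bar F_k\,(P_j\bar P_k+Q_j\bar Q_k)U
 =H_U(\mathbf F,i\mathbf F)\le2\eps|\mathbf F|^2 .
\end{equation}

On the function $e^{i\zeta\cdot x-z^*M_\zeta z}$, the fields
$\partial_j,\bar\partial_j,X_j,\bar X_j$ act as multiplication by
\[
 -(M_\zeta\bar z)_j,\qquad-(M_\zeta z)_j,\qquad i(M_\zeta z)_j,\qquad
 i(M_\zeta\bar z)_j .
\]
So $\bar P_j$ and $\bar Q_j$ annihilate every lift, and $P_j$ and $Q_j$
annihilate its conjugate. The second identity in \eqref{eq:M} gives
\[
 \sum_jP_jF_j=-2\bar z_1G,\qquad\sum_jQ_jF_j=-2z_1G .
\]
Since $F_1=F$, we obtain
$\sum_jP_j(hF_j\bar F_k)=\bar z_1(h'F-2hG)\bar F_k$, and then
\[
 \sum_{j,k}\bar P_kP_j(hF_j\bar F_k)
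 =(sh')'|F|^2-2(sh)'G\bar F-2sh'F\bar G+4sh|G|^2 .
\]
The same identity holds with $Q$ in place of $P$. The real part of its right side
is at least the bracket in the statement. Multiply \eqref{eq:pointwise} by $h$,
integrate by parts twice, and use $U\ge0$.
\end{proof}

\subsection{From the sum to the square function}
\begin{proposition}[Weighted inequality]\label{prop:weighted}
Let $w\ge0$, and let $U$ be an $\eps$-weight with $U(x,z)\ge(w*\rho)(x)$ whenever
$|z|\le1$. Then for every Schwartz family $g$,
\[
 \int_{\R^d}|Tg|^2w\lesssim\log R\int_{\R^d}|g|^2\,(U_*+\eps R).
\]
\end{proposition}
\begin{proof}
Put $f=Tg$, $f_l=(R\sigma(D)/K)^lf$ and $S=\sum_{l\ge0}|f_l^\sharp|^2$. Then
$\|f_l\|_2\lesssim2^{-l}\|g\|_2$. The sum over $l$ will absorb the term $G$,
which is caused by the thickness of the cone.

\textbf{One radial comparison.} Apply Lemma~\ref{lem:current} to each $f_l$,
writing $\mathbf F_l$ for the corresponding vector, and add. Since
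$\sigma(D)f_l=(K/R)f_{l+1}$ and $\sum_l|f_l^\sharp||f_{l+1}^\sharp|\le S$,
\begin{equation}\label{eq:summed}
 \int US\,\Bigl[(sh')'-\frac{2K}R|h+2sh'|\Bigr]
 \le\eps\sum_l\int h\,|\mathbf F_l|^2 .
\end{equation}
Take $\lambda=4K/R$ and $h(s)=e^{\lambda s}\log(1+s)\,\chi(s/R)$, where
$\chi\ge0$ is smooth, equals $1$ on $[0,1]$, and vanishes on $[2,\infty)$. For
$s\le R$ we have $h'\ge0$ and
\[
 (sh')'=\lambda(h+sh')+e^{\lambda s}\Bigl(\frac{\lambda s}{1+s}+\frac1{(1+s)^2}\Bigr).
\]
So the bracket in \eqref{eq:summed} is at least $(1+s)^{-2}$ there. For
$R\le s\le2R$ it is $O(R^{-1}\log R)$. By Plancherel and \eqref{eq:M},
$\iint|\mathbf F_l|^2\dd x\dd z'\lesssim\|f_l\|_2^2$ for $s\le2R$. Therefore
\begin{equation}\label{eq:radial}
 \int_{\{|z|\le1\}}US\lesssim
 \log R\,\Bigl(\frac1R\int_{\{R\le s\le2R\}}US+\eps R\,\|g\|_2^2\Bigr).
\end{equation}

\textbf{The inner region.} Let $|z|\le1$. We recover $f$ from
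$f^\sharp(\cdot,z)$ by the multiplier $e^{z^*M_\zeta z}$ times a fixed smooth
cutoff. Its kernel is $O(\rho)$, so $|f|^2\lesssim\rho*|f^\sharp(\cdot,z)|^2$ by
Cauchy--Schwarz. Integrating against $w$, and then in $z$, gives
\begin{equation}\label{eq:inner}
 \int|f|^2w\lesssim\int_{\{|z|\le1\}}US .
\end{equation}

\textbf{The outer region.} For $\tilde z\in\C^n$, let $k_{l,\tilde z}$ be the
kernel of the multiplier $(\sigma/K)^le^{-\tilde z^*M_\zeta\tilde z}m(\zeta)$.
By \eqref{eq:A},
\[
 f_l^\sharp(x,z)=\sum_\theta\int k_{l,A_\theta^{-1}z}(y)\,
 g_\theta(x-\Lambda_\theta y)\dd y .
\]
Suppose $|\tilde z_1|\le2$. The multiplier has fixed compact support. By
\eqref{eq:M}, its derivatives of order at most $N$ are
$O((1+l)^N2^{-l}e^{-c|\tilde z|^2})$. Hence
\[
 |k_{l,\tilde z}(y)|\lesssim(2/3)^l\br y^{-N}\br{\tilde z}^{-N}.
\]
If $R\le s\le2R$, this applies to $\tilde z=A_\theta^{-1}z$. The points
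$z_1v_\theta$ are then $c$-separated, so \eqref{eq:Ainv} gives
$\sum_\theta\br{A_\theta^{-1}z}^{-N}\lesssim1$. By Cauchy--Schwarz,
\[
 S(x,z)\lesssim\sum_\theta\br{A_\theta^{-1}z}^{-N}
 \int\br y^{-N}|g_\theta(x-\Lambda_\theta y)|^2\dd y .
\]
The real Jacobian of $A_\theta$ on $\C^n$ is $R$. Changing variables and applying
Lemma~\ref{lem:mean}, we get
\begin{align*}
 \frac1R\int_{\{R\le s\le2R\}}US
 &\lesssim\sum_\theta\int|g_\theta(x)|^2
 \iint\frac{U(x+\Lambda_\theta y,A_\theta z)}{\br y^N\br z^N}\dd y\dd z\dd x\\
 &\lesssim\int|g|^2\,(U_*+\eps R).
\end{align*}
Combine this with \eqref{eq:radial} and \eqref{eq:inner}.
\end{proof}

\section{Construction of the weight}\label{sec:weight}
\begin{proposition}[A majorant with controlled norm]\label{prop:majorant}
Let $0<\eps<1/2$. Let $w\ge0$ be supported in $\{|x|\le1/\eps\}$, with
$\|w\|_n\le1$. There is a $2\eps$-weight $U$ such that $U(x,z)\ge(w*\rho)(x)$
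whenever $|z|\le1$, and
\[
 \|(U_*-3\eps)_+\|_{L^n(\R^d)}\lesssim\log(1/\eps).
\]
\end{proposition}
\begin{proof}
Put $W=w*\rho$. Then $\|W\|_n\lesssim1$ and
$|\nabla W|+|\nabla^2W|\lesssim W\lesssim1$. By H\"older's inequality,
$W(x)\le\eps$ for $|x|\ge C/\eps$. Fix a smooth $\varphi$ on $\C^n$ with
$\1_{\{|z|\le1\}}\le\varphi\le\1_{\{|z|\le2\}}$, and define the obstacle
\[
 \phi(x,z)=W(x)\varphi(z)-\eps .
\]
We write $q=(x,z)$. The constants denoted $C_\eps$ below are used only
qualitatively.

\textbf{The envelope.} Translations in $z$ do not preserve $H$. To repair this,
add a variable $\eta\in\C^n$, and define $\widetilde H$ by \eqref{eq:H} with
$X_j$ replaced by $\widetilde X_j=X_j+\partial/\partial\eta_j$. Then
$\widetilde H=H$ on functions independent of $\eta$, and
$\widetilde H_{|\eta|^2}=1$. For $h=(y,c)\in\R^d\times\C^n$, the affine map
\[
 \Psi_h(x,z,\eta)=\Bigl(x+y+2\Re\sum_{j,k}\eta_jc_kE_{jk},\ z+c,\ \eta\Bigr)
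\]
preserves each of the fields $\partial_j$ and $\widetilde X_j$. Hence
$\widetilde H_{V\circ\Psi_h}=\widetilde H_V\circ\Psi_h$.

Let $\mathcal V$ be the class of smooth real functions $V(q,\eta)$ with
$V\ge\phi_+$ and $\widetilde H_V\le\eps$. It is invariant under translations in
$\eta$, so
\[
 u(q)=\inf_{V\in\mathcal V}V(q,\eta)
\]
does not depend on $\eta$. Let $\chi$ be smooth with
$\1_{B_1}\le\chi\le\1_{B_2}$, and put $\mu=\max\phi_+\lesssim1$. The function
$\mu\chi(x/r^2,z/r)$ has $H=O(r^{-2})$. For $r=C/\eps$, with $C$ large, it
belongs to $\mathcal V$. Thus $\phi_+\le u\le\mu$ and $\supp u\subset B_{2r}$.

\textbf{Semiconvexity.} Let $V_1,V_2\in\mathcal V$ and $t=C|h|^2$, and put
\[
 V_0=\tfrac12(V_1\circ\Psi_h+V_2\circ\Psi_{-h})+t(1+|\eta|^2)\ge0 .
\]
The maps $\Psi_{\pm h}$ move a point by opposite vectors of length
$O(|h|\br\eta)$, and $\nabla^2\phi$ is bounded. So Taylor's formula gives
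$V_0\ge\phi$ if $C$ is large. Also $\widetilde H_{V_0}\le\eps+t$. Therefore
$(\eps V_0+t\mu)/(\eps+t)\in\mathcal V$, and $u\le V_0+t\mu/\eps$. Set $\eta=0$
and take the infimum over $V_1$ and $V_2$:
\[
 u(q)\le\tfrac12\bigl(u(q+h)+u(q-h)\bigr)+C_\eps|h|^2 .
\]
Thus $u+C_\eps|q|^2$ is midpoint convex and locally bounded, hence convex. In
particular $u$ is Lipschitz.

\textbf{The Hessian is bounded.} For $\delta>0$, let $|t|_\delta$ be a smooth
convex function equal to $|t|$ for $|t|\ge\delta$. Put
\[
 \smin_\delta(a,b)=\tfrac12(a+b-|a-b|_\delta)+\delta .
\]
This lies between $\min(a,b)$ and $\min(a,b)+\delta$, and equals the latter when
$|a-b|\ge\delta$. It is concave, and its two partial derivatives are nonnegative
with sum $1$. By the chain rule, $\mathcal V$ is closed under $\smin_\delta$.
Since $u$ is continuous, a finite covering argument now shows that $u$ is a
locally uniform limit of members of $\mathcal V$. Hence $H_u\le\eps$ as a
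distribution. Semiconvexity and compact support give $H_u\ge-C_\eps$. So $H_u$ is
a bounded function. By Alexandrov's theorem, at almost every point $u$ has a
second-order Taylor polynomial, and $H_u$ can be computed from it.

\textbf{The determinant.} Let $q_0$ be such a point, with $u(q_0)>0$ and
$H_u(q_0)\le\eps$.

Suppose first that $u(q_0)>\phi(q_0)$. We claim that $\det(\eps-H_u(q_0))=0$.
Otherwise $H_u(q_0)<\eps$. Let $\Pi_0$ be the Taylor polynomial, and put
\[
 \Pi(q,\eta)=\Pi_0(q)+\gamma\bigl(|q-q_0|^2+|\eta|^2-\varrho^2/2\bigr).
\]
Choose $\gamma>0$ small, and then $\varrho>0$ small. On the closed ball of radius
$\varrho$ about $(q_0,0)$ we have $\widetilde H_\Pi\le\eps$ and $\Pi\ge\phi_+$.
On its boundary we have $\Pi>u$, so some $V\in\mathcal V$ satisfies $V<\Pi$
there. For small $\delta$, the function equal to $\smin_\delta(V,\Pi)$ in the
ball and to $V+\delta$ outside is smooth and belongs to $\mathcal V$. Its value at
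$(q_0,0)$ is at most $u(q_0)-\gamma\varrho^2/2+\delta<u(q_0)$. This contradiction
proves the claim.

Suppose next that $u(q_0)=\phi(q_0)$. Then $|z|\le2$ and $\eps<W$ at $q_0$. Since
$u-\phi$ has a minimum there, $0\le\eps-H_u\le\eps-H_\phi\lesssim W$ at $q_0$.
The two cases give
\begin{equation}\label{eq:mass}
 \int_{\{u>0\}}\det(\eps-H_u)^{1/2}\lesssim\int_{\R^d}W^n\lesssim1,
\end{equation}
with a constant independent of $\eps$.

\textbf{Smoothing.} Form $u_\delta$ by mollifying $u$ with nonnegative compactly
supported kernels, first in $x$ at scale $\delta$ and then in $z$ at scale
$\delta^2$. The first mollification commutes with $H$. After it, every second
derivative containing an $x$ derivative is bounded by $C_\eps/\delta$, because
$u$ is Lipschitz. Only these derivatives have nonconstant coefficients in $H$.
So the second mollification commutes with $H$ up to a uniform error
$C_\eps\delta$. It follows that, as $\delta\to0$,
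\[
 u_\delta\to u\ \text{uniformly},\qquad
 H_{u_\delta}\to H_u\ \text{boundedly and in }L^1,\qquad
 H_{u_\delta}\le\eps_\delta:=\eps+C_\eps\delta .
\]
Take $\delta$ so small that $|u_\delta-u|\le\eps$, $\eps_\delta\le2\eps$,
$\supp u_\delta\subset B_{3r}$, and, by \eqref{eq:mass},
\[
 \int_{\{u>0\}}\det(\eps_\delta-H_{u_\delta})^{1/2}\lesssim1 .
\]
Since $\{u_\delta>\eps\}\subset\{u>0\}$, Lemma~\ref{lem:det} gives
\[
 \int_{\{|z|\le1\}}(u_\delta-\eps)_+^n\lesssim[\log(1/\eps)]^n .
\]
Put $U=u_\delta+2\eps$. This is a $2\eps$-weight with $U\ge u+\eps\ge W\varphi$.
For every $|z|\le1$ we have $U_*(x)-3\eps\le u_\delta(x,z)-\eps$, which gives the
norm bound.
\end{proof}

\section{The endpoint and the full exponent range}\label{sec:end}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
\textbf{The local estimate.} Let $\mathcal C$ be a cube of side $R^2$. We claim
that, for every family $g$ supported in $\mathcal C$,
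\begin{equation}\label{eq:local}
 \|Tg\|_{L^{p_n}(3\mathcal C)}\lesssim\log R\,\|g\|_{p_n}.
\end{equation}
We may assume that $\mathcal C$ is centered at the origin and that $g$ is smooth.
Let $w\ge0$ be supported in $3\mathcal C$, with $\|w\|_n\le1$. Take
$\eps=R^{-2d-1}$, so that $\eps R\,|\mathcal C|^{1/n}\le1$, and let $U$ be given
by Proposition~\ref{prop:majorant}. The exponent dual to $p_n/2$ is $n$. By
Proposition~\ref{prop:weighted} and H\"older's inequality,
\[
 \int|Tg|^2w\lesssim\log R\,\|g\|_{p_n}^2\,\|U_*+\eps R\|_{L^n(\mathcal C)}
 \lesssim(\log R)^2\|g\|_{p_n}^2 .
\]
Taking the supremum over $w$ gives \eqref{eq:local}.

\textbf{The global estimate.} The kernel of $m(\Lambda_\theta^TD)$ is the
push-forward of a fixed Schwartz density under $\Lambda_\theta$, and
$\|\Lambda_\theta\|\lesssim R$. Its $L^1$ norm on $\{|x|>R^2\}$ is therefore
$O(R^{-n})$. These tails together define an operator of norm $O(1)$ from
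$L^{p_n}(\ell^2)$ to $L^{p_n}$. The remaining part of $T$ still satisfies
\eqref{eq:local}, and it sends families supported in $\mathcal C$ to functions
supported in $3\mathcal C$. Tile $\R^d$ by such cubes and sum the $p_n$-th
powers. This gives, for all $g$,
\[
 \|Tg\|_{p_n}\lesssim\log R\,\|g\|_{p_n}.
\]

\textbf{Lower exponents.} No condition has been placed on the Fourier support of
$g$, so we can interpolate this bound with \eqref{eq:L2}. If
$1/p=(1-\alpha)/2+\alpha/p_n$, then $\alpha=n(1-2/p)$, and Riesz--Thorin gives
$\|Tg\|_p\lesssim(\log R)^\alpha\|g\|_p$. The choice $g_\theta=f_\theta$ proves
\eqref{eq:main}.
\end{proof}

\end{document}
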